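\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title{A sharp estimate and a diamagnetic inequality for negative eigenvalues of
two-dimensional Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We prove that in two dimensions the Birman-Schwinger bound, optimised over the choice of the
unperturbed operator, is equivalent to the number of negative eigenvalues of a Schr\"odinger
operator. The constants are absolute and there is no loss in the coupling constant. We also prove
that, for every planar domain and every real potential, a magnetic field can increase the number of
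eigenvalues below any given level by at most an absolute factor. Both results are false in
dimension three.
\end{abstract}

\section{Introduction}

Let $N_-(V)$ be the number of negative eigenvalues of $-\Delta - V$ on $L_2(\mathbb{R}^2)$. The
Cwikel-Lieb-Rozenblum inequality is not available in the plane. Its place is taken by estimates
that combine logarithmically weighted integrals of $V$ with $L\log L$ or $L_p$ norms
(see \cite{GN, KS, LS, Sha, Sol}). E. Shargorodsky \cite{Sha} compared the main estimates of this kind
and observed that each of them can have an infinite right-hand side when $N_-(V)$ is finite.
He also pointed out why this is hard to avoid: $N_-(\alpha V)$ can be infinite for $\alpha > 1$ and
finite for $\alpha < 1$, with arbitrarily fast or slow growth as $\alpha \to 1 - 0$. An argument
that gives away a constant factor in front of $V$, however close to 1, cannot follow this behaviour.

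We show that the bound of Birman \cite{Bir} and Schwinger \cite{Sch} does follow it, provided one
chooses the unperturbed operator well. Let $W \ge 0$ be such that $-\Delta - V + W$ is positive,
and let $G_W$ be its Green function. Treating $-W$ as the perturbation, one gets
\begin{equation}\label{introBS}
N_-(V) \le \iint W(x)\, G_W(x, y)^2\, W(y)\, dx\, dy .
\end{equation}
Our first result is that the infimum of the right-hand side over $W$ does not exceed an absolute
constant times the left-hand side. This is Theorem \ref{square} for a square and Theorem
\ref{plane} for the whole plane, where one takes a supremum over an exhaustion by squares. The
resulting estimate is finite exactly when $N_-(V)$ is, and it has the right order for every $V$.

The right-hand side of \eqref{introBS} involves only a positive kernel, and this leads to our second
result. Let $N_-(A, V)$ be the number of negative eigenvalues of $(i\nabla + A)^2 - V$. The
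diamagnetic inequality says that a magnetic field does not lower the ground state energy. It has long
been known that this does not extend to higher eigenvalues (see \cite{AHS}, and
\cite{ELV, FH, FLW} for related questions and counterexamples). We prove that in the plane it does
extend, up to an absolute factor in the number of the eigenvalue:
\begin{equation}\label{introDia}
N_-(A, V) \le \mbox{const}\, N_-(V)
\end{equation}
(Theorem \ref{dia} and Corollary \ref{eigen}). The domain and the field are arbitrary, $V$ may
change sign, and it is the same $V$ on both sides. Earlier transference results
\cite{Fr, Roz, RS} carry semi-classical bounds from the non-magnetic operator to the magnetic one. We
are not aware of an earlier comparison of the two numbers for an individual potential. Inequality
\eqref{introDia} makes every known upper estimate for $N_-(V)$ magnetic. It also contains the lower
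estimate of $N_-(V)$ by $\int V$ (see Section \ref{Compar}).

Both results come from a theorem on finite planar graphs (Theorem \ref{graph}), in which $W$ is
found as the minimiser of a regularised determinant. Planarity is essential: in $\mathbb{R}^3$ one
can have $N_-(V) = 1$ with $N_-(A, V)$ arbitrarily large (Theorem \ref{3d}).

\section{Notation and auxiliary results}

For a Hermitian form $\mathbf{q}$, we denote by $N_-(\mathbf{q})$ (respectively $N_{\le}(\mathbf{q})$)
the supremum of the dimensions of the subspaces on which $\mathbf{q}$ is negative definite
(respectively non-positive). For a self-adjoint operator $T$, we write $T[u]$ for its form and use
the same notation $N_-(T)$, $N_\le(T)$. Functions are identified with the corresponding multiplication operators.

Let $\Omega \subseteq \mathbb{R}^2$ be open and let $V \in L_{1, \rm loc}(\Omega)$ be real. Let
$A_1$, $A_2$ be Hermitian $r\times r$ matrices with entries in $L_{2, \rm loc}(\Omega)$. The case
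$r = 1$ is that of a usual magnetic field. Set
\begin{eqnarray*}
&& \mathcal{E}_V[u] := \int_\Omega \left(|\nabla u|^2 - V|u|^2\right) dx , \ \ \ u \in C_0^\infty(\Omega) , \\
&& \mathcal{E}_{A, V}[u] := \int_\Omega \Big(\sum_{k = 1}^2 |\partial_k u - iA_k u|^2 - V|u|^2\Big) dx ,
\ \ \ u \in C_0^\infty(\Omega, \mathbb{C}^r) .
\end{eqnarray*}
Mollification shows that $N_-$ does not change if one admits all compactly supported Lipschitz
functions. If $\Omega = \mathbb{R}^2$ and $V \ge 0$, then truncation of $V$ shows that
$N_-(\mathcal{E}_V)$ is the same as for the domain $W^1_2\cap L_2(V dx)$ used in \cite{Sha}.

Let $T$ be self-adjoint, let $W \ge 0$ be bounded, and let $T + W$ be positive definite. Set
$$
K := W^{1/2}(T + W)^{-1}W^{1/2} , \ \ \ S(T, W) := \tr K^2 .
$$
In all our applications $K$ is compact.

\begin{lemma}\label{BS}{\rm (Cf. \cite{Bir, Sch})}
One has $N_\le(T) \le S(T, W)$, and $S(T, W)$ does not increase when $T$ increases. If
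$T + \frac12 W \ge 0$, then $0 \le K \le 2$.
\end{lemma}
\begin{proof}
The nonzero eigenvalues of $K$ are those of $(T + W)^{-1/2}W(T + W)^{-1/2}$, i.e. they are the
positive successive maxima of the quotient
\begin{equation}\label{quot}
W[u]\big/\big(T[u] + W[u]\big) .
\end{equation}
This quotient is at least 1 if $T[u] \le 0$, it is monotone in $T$, and it is at most 2 if
$T + \frac12 W \ge 0$.
\end{proof}

The next lemma is the only place where we use planarity. It is a standard variant of the separator
lemma of Lipton and Tarjan \cite{LT} (see also \cite[Section 3]{DMW}). A {\it root path} in a rooted
tree is a path that starts at the root.

\begin{lemma}\label{sep}
Let $\Gamma$ be a finite connected planar graph with a vertex set $X$ and a rooted spanning tree
$\mathcal{T}$. Let $m$ be a measure on $X$ and let $M > 0$. Then there is a union $Z$ of at most
$3m(X)/M$ root paths such that $m(U) \le M$ for every connected component $U$ of $\Gamma\setminus Z$.
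\end{lemma}
\begin{proof}
The statement is obvious if $X$ has fewer than three points. Otherwise we can add edges and assume
that $\Gamma$ triangulates the sphere. Join two faces if they share an edge that does not belong to
$\mathcal{T}$. This gives a tree $\mathcal{T}^*$ on the set of faces (the dual spanning tree). Assign
the mass of each vertex to one of the faces incident with it.

Choose a root in $\mathcal{T}^*$. While the remaining part of $\mathcal{T}^*$ has mass greater than $M$,
take a face whose subtree has mass greater than $M$ and is minimal with this property, mark the face,
and delete its subtree. At most $m(X)/M$ faces get marked, and each component of $\mathcal{T}^*$ without
the marked faces has mass at most $M$. Let $Z$ be the union of the root paths of $\mathcal{T}$ that end
at the vertices of the marked faces.

Let $U$ be a component of $\Gamma\setminus Z$. The faces incident with $U$ are not marked, and it is
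enough to show that no marked face separates two of them in $\mathcal{T}^*$. If one did, the path in
$\mathcal{T}^*$ between these two faces would cross a side $xy \notin \mathcal{T}$ of a marked face. The
edge $xy$ and the path from $x$ to $y$ in $\mathcal{T}$ form a cycle with vertices in $Z$, and
$\mathcal{T}^*$ crosses this cycle only at $xy$. So the two faces would lie on different sides of the
cycle. This is impossible, because $U$ is connected and does not meet the cycle.
\end{proof}

We will pass from graphs to the plane with the help of piecewise linear functions. Cut the squares of
the lattice $h\mathbb{Z}^2$ into triangles along parallel diagonals. For $x \in h\mathbb{Z}^2$, let
$\phi_x$ be the continuous function that is affine on each triangle, equals 1 at $x$, and vanishes at
the other lattice points. For a finitely supported $f$ on $h\mathbb{Z}^2$ and $V \in L_1(\mathbb{R}^2)$, set
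$$
Jf := \sum_x f(x)\phi_x , \ \ \ a[f] := \sum_x \sum_{k = 1}^2 |f(x + he_k) - f(x)|^2 , \ \ \
V_x := \int V\phi_x .
$$
Let $\eta_h := 2\sup_\tau \int_\tau |V|$, where $\tau$ runs over the triangles. Clearly $\eta_h \to 0$ as
$h \to 0$.

\begin{lemma}\label{interp}
$\displaystyle \int |\nabla Jf|^2 = a[f]$ \ and \
$\displaystyle \Big|\int V|Jf|^2 - \sum_x V_x|f(x)|^2\Big| \le \eta_h\, a[f]$.
\end{lemma}
\begin{proof}
The integral of $|\nabla Jf|^2$ over a triangle is half the sum of the squared increments of $f$ along
its two legs, and every lattice edge is a leg of two triangles. This proves the equality. Since
$\sum_x \phi_x = 1$, on a triangle $\tau$ we have
$$
0 \le \sum_x \phi_x|f(x)|^2 - |Jf|^2 = \frac12\sum_{x, y}\phi_x\phi_y|f(x) - f(y)|^2
\le h^2|\nabla Jf|^2 = 2\int_\tau |\nabla Jf|^2 .
$$
Multiply by $|V|$, integrate over $\tau$, and sum over the triangles.
\end{proof}

\section{A Birman-Schwinger type estimate on planar graphs}\label{Graphs}

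Let $X$ be a finite set. We call a real symmetric matrix $H = (H_{xy})_{x, y \in X}$ a
{\it planar Schr\"odinger matrix} if $H_{xy} \le 0$ for $x \ne y$, and if the graph $\Gamma$ formed by the
pairs $x \ne y$ with $H_{xy} < 0$ is planar. There are no restrictions on the diagonal, on the sizes of the
entries, or on the degrees of the vertices.

\begin{theorem}\label{graph}
For every planar Schr\"odinger matrix $H$, there exists $W : X \to [0, +\infty)$ such that
$H + \frac12 W \ge 0$, \ $H + W > 0$, and
\begin{equation}\label{graphest}
N_\le(H) \le S(H, W) \le C_1 N_\le(H) , \ \ \ C_1 := 2.1\cdot 10^7 .
\end{equation}
\end{theorem}

The first inequality in \eqref{graphest} is contained in Lemma \ref{BS}. To prove the second one,
choose a small $\varepsilon > 0$ such that $N_-(H - \varepsilon) = N_\le(H)$ and no principal minor of
$H - \varepsilon$ vanishes. By Lemma \ref{BS}, a function $W$ that works for $H - \varepsilon$ also works
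for $H$. We can treat the components of $\Gamma$ separately and take $W = 0$ on those where the matrix is
positive definite. So, in the rest of this section we assume that {\it $\Gamma$ is connected,
$N_-(H) \ge 1$, and all principal minors of $H$ are nonzero}. All functions in this section are real.

\begin{lemma}\label{extremal}
There exist $W \ge 0$ and $v > 0$ such that $H + \frac12 W \ge 0$, \ $(H + \frac12 W)v = 0$, \ $H + W > 0$,
and the matrix $G := (H + W)^{-1}$ satisfies
\begin{equation}\label{EL}
p(x) := \sum_{y \in X} G_{xy}^2 W(y) \ge v(x)^2 , \ \ \ \forall x \in X ,
\end{equation}
with equality whenever $W(x) > 0$.
\end{lemma}
\begin{proof}
The set $\mathcal{M} := \{W \ge 0 : \ H + \frac12 W \ge 0\}$ is closed and nonempty, and $0 \notin \mathcal{M}$.
We claim that there exists $c > 0$ such that
\begin{equation}\label{unif}
H + W \ge c , \ \ \ \forall W \in \mathcal{M} .
\end{equation}
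Suppose not. Then there are $W_n \in \mathcal{M}$ and unit vectors $u_n \to u$ with $(H + W_n)[u_n] \to 0$.
The non-negative quantities $(H + \frac12 W_n)[u_n]$ and $\frac12 W_n[u_n]$ both tend to zero. Hence
$H[u] = 0$, and $W_n \to 0$ on the support of $u$. The principal submatrix of $H$ corresponding to this
support is a limit of non-negative definite matrices, and its form vanishes on $u$. So it is singular,
which is a contradiction.

Consider on $\mathcal{M}$ the function
$$
\Phi(W) := \ln\det(H + W) - \tr \left(W(H + W)^{-1}\right) .
$$
The trace lies between $0$ and $2\,\mbox{card}\, X$ by Lemma \ref{BS}. It follows from \eqref{unif} that
$\Phi(W) \to +\infty$ as $W \to \infty$ in $\mathcal{M}$. Let $W$ be a minimiser. We have
$$
\frac{\partial \Phi}{\partial W(x)} = G_{xx} - G_{xx} + (GWG)_{xx} = p(x) ,
$$
and $p(y) \ge G_{yy}^2W(y) > 0$ if $W(y) > 0$.

By the Perron-Frobenius theorem, the lowest eigenvalue $\lambda$ of $H + \frac12 W$ is simple and has a
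unit eigenvector $v > 0$. Hence $\lambda$ depends smoothly on $W$, and
$\partial\lambda/\partial W(x) = v(x)^2/2$. Take any $y$ with $W(y) > 0$. If $\lambda$ were positive,
we could lower $\Phi$ by decreasing $W(y)$. So $\lambda = 0$. For any $x \in X$ and $s > 1$, the function
$$
W + t\left(s\, v(x)^{-2}\delta_x - v(y)^{-2}\delta_y\right)
$$
belongs to $\mathcal{M}$ for small $t > 0$, since the derivative of $\lambda$ in this direction is
$(s - 1)/2 > 0$. Therefore $s\, p(x)/v(x)^2 \ge p(y)/v(y)^2$. Letting $s \to 1$, we see that $p/v^2$ attains
its minimum at every point where $W > 0$. This minimum is positive, and it remains to multiply $v$ by a
constant.
\end{proof}

Fix such $W$ and $v$, and write $S := S(H, W)$. Set
$$
m(x) := W(x)v(x)^2 , \ \ \ c_{xy} := -H_{xy}v(x)v(y) ,
$$
$$
\|f\|^2 := \sum_x m(x)f(x)^2 , \ \ \ D[f] := \sum_{\{x, y\}} c_{xy}\big(f(x) - f(y)\big)^2 ,
$$
where the last sum is over the edges of $\Gamma$. The equation $(H + \frac12 W)v = 0$ gives the ground state
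representation $(H + \frac12 W)[vf] = D[f]$. Hence
\begin{equation}\label{gsr}
H[vf] = D[f] - \frac12\|f\|^2 , \ \ \ \ Q[f] := (H + W)[vf] = D[f] + \frac12\|f\|^2 .
\end{equation}
Choose a basis $(f_j)$ that is orthonormal with respect to $Q$ and orthogonal with respect to $\|\cdot\|$,
and let $\kappa_j := \|f_j\|^2 \in [0, 2]$. Then $G_{xy} = v(x)v(y)\sum_j f_j(x)f_j(y)$ and
$p(x) = v(x)^2\sum_j \kappa_j f_j(x)^2$. So \eqref{EL} takes the form
\begin{equation}\label{lower}
\sum_j \kappa_j f_j(x)^2 \ge 1 , \ \ \ \forall x \in X ,
\end{equation}
with equality on the support of $m$. Summing against $m$, we get
\begin{equation}\label{mass}
S = \sum_x W(x)p(x) = \sum_j \kappa_j^2 = m(X) .
\end{equation}

Define a map of $X$ into a Euclidean space, and the lengths of the edges of $\Gamma$, by
$$
\Psi(x) := \big(\kappa_j f_j(x)\big)_j , \ \ \ \ell_{xy} := |\Psi(x) - \Psi(y)| .
$$
Since $D[f_j] \le Q[f_j] = 1$,
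\begin{equation}\label{energy}
\sum_{\{x, y\}} c_{xy}\ell_{xy}^2 = \sum_j \kappa_j^2 D[f_j] \le S .
\end{equation}
For $E \subseteq X$, let
$$
\capa E := \min\{Q[f] : \ f \ge 1 \mbox{ on } E\} .
$$
Truncation shows that the minimum is attained at a function with values in $[0, 1]$. For non-negative
$f$ and $g$, one has $Q[\max\{f, g\}] \le Q[f] + Q[g]$. So $\capa$ is subadditive.

\begin{lemma}\label{path}
The set of vertices of any path in $\Gamma$ of length at most $R$ has capacity at most $180(R + 1)$.
\end{lemma}
\begin{proof}
We first show that for every $x \in X$ there exists $\rho(x) \in (0, 1]$ such that
\begin{equation}\label{ball}
\capa\{y : \ |\Psi(y) - \Psi(x)| \le \rho(x)\} \le 180\, \rho(x) .
\end{equation}
Since $\frac15\sum_{i \ge 0} 2^{-i/3} < 1$, it follows from \eqref{lower} that there exists
$t \in \{1, \frac12, \frac14, \dots\}$ for which
$$
b := \sum_{j \in I}\kappa_j f_j(x)^2 \ge \frac15\, t^{1/3} , \ \ \mbox{ where } \ \
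I := \{j : \ t < \kappa_j \le 2t\} .
$$
Let $g := \frac2b\sum_{j \in I}\kappa_j f_j(x) f_j$. Then $g(x) = 2$,
$$
Q[g] = \frac{4}{b^2}\sum_{j \in I}\kappa_j^2 f_j(x)^2 \le \frac{8t}{b}\, ,
$$
and the Cauchy-Schwarz inequality gives
$$
|g(y) - g(x)| \le \frac2b\Big(\sum_{j \in I} f_j(x)^2\Big)^{1/2}|\Psi(y) - \Psi(x)|
\le \frac{2}{\sqrt{tb}}\, |\Psi(y) - \Psi(x)| .
$$
Take $\rho(x) := \min\{1, \frac12\sqrt{tb}\}$. Then $g \ge 1$ on the set in \eqref{ball}, and
$$
\frac{Q[g]}{\rho(x)} \le \max\left\{\frac{8t}{b}, \ \frac{16\, t^{1/2}}{b^{3/2}}\right\}
\le \max\left\{40, \ 16\cdot 5^{3/2}\right\} < 180 .
$$

Now let $x_1$ be the first vertex of the path. Given $x_q$, let $x_{q + 1}$ be the first subsequent
vertex with $|\Psi(x_{q + 1}) - \Psi(x_q)| > \rho(x_q)$, if there is one. The sets \eqref{ball} with centres
$x_q$ cover the path. The part of the path between $x_q$ and $x_{q + 1}$ is longer than $\rho(x_q)$, so
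$\sum_q \rho(x_q) \le R + 1$. The lemma follows by subadditivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
By \eqref{gsr}, we need many linearly independent functions with $D[f] < \frac12\|f\|^2$. Let
$$
R := 36 , \ \ \ M := 128\cdot 540\,(R + 1) = 2557440 .
$$
Choose a root in $X$, and let $d(x)$ be the length of a shortest path from the root to $x$ with respect
to the lengths $\ell_{xy}$. Let $\mathcal{T}$ be a spanning tree whose root paths are shortest paths.

Since $\sin^2 + \cos^2 = 1$, it follows from \eqref{mass} that, for $\beta = 0$ or for $\beta = R/2$, the function
$$
F(x) := \left|\sin\frac{\pi(d(x) - \beta)}{R}\right|
$$
satisfies $\|F\|^2 \ge S/2$. Split $X$ into the layers
$$
L_i := \{x : \ iR \le d(x) - \beta < (i + 1)R\} , \ \ \ i \in \mathbb{Z} .
$$
For every edge $xy$, we have $|d(x) - d(y)| \le \ell_{xy}$. If $x$ and $y$ lie in different layers, the
sine has a zero between $d(x)$ and $d(y)$. Hence
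\begin{equation}\label{Flip}
|F(x) - F(y)| \le \frac{\pi\ell_{xy}}{R} \ \mbox{ always}, \ \ \ \
F(x) + F(y) \le \frac{\pi\ell_{xy}}{R} \ \mbox{ for different layers}.
\end{equation}

Apply Lemma \ref{sep} to $\Gamma$, $\mathcal{T}$ and the restriction of $m$ to $L_i$. Let $Z_i$ be the
intersection of the resulting set with $L_i$. Every component of the graph induced on $L_i\setminus Z_i$
has mass at most $M$. We call these components, for all $i$, {\it cells}. A root path meets a layer in a
path of length at most $R$. So $Z := \bigcup_i Z_i$ is a union of at most $3S/M$ such paths, and Lemma
\ref{path} gives
$$
\capa Z \le 540(R + 1)S/M = S/128 .
$$
Take $\chi : X \to [0, 1]$ with $\chi = 1$ on $Z$ and $Q[\chi] \le S/128$. The function
$g := \max\{F - \chi, 0\}$ vanishes on $Z$, and $0 \le g \le 1$. For a cell $U$, let $g_U$ be equal to $g$
on $U$ and to zero elsewhere. Since $F \le g + \chi$ and $\|\chi\|^2 \le S/64$,
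\begin{equation}\label{gmass}
\sum_U \|g_U\|^2 = \|g\|^2 \ge \left(\frac1{\sqrt2} - \frac18\right)^2 S \ge \frac{S}4\, .
\end{equation}

Consider an edge $xy$ and the sum $\sum_U (g_U(x) - g_U(y))^2$. If $x$ and $y$ lie in the same cell, or if
one of them lies in $Z$, this sum equals $(g(x) - g(y))^2$. Otherwise $x$ and $y$ lie in different layers,
and the sum equals $g(x)^2 + g(y)^2 \le (F(x) + F(y))^2$. By \eqref{Flip}, in both cases it does not exceed
$2(\pi\ell_{xy}/R)^2 + 2(\chi(x) - \chi(y))^2$. Now \eqref{energy} implies
\begin{equation}\label{genergy}
\sum_U D[g_U] \le \left(\frac{2\pi^2}{36^2} + \frac1{64}\right) S \le \frac{S}{32}\, .
\end{equation}

Call a cell {\it good} if $4D[g_U] < \|g_U\|^2$. By \eqref{genergy}, the other cells contribute at most
$S/8$ to the sum in \eqref{gmass}. Each cell contributes at most $m(U) \le M$. So there are at least
$S/(8M)$ good cells. Let $f = \sum\alpha_U g_U$ be a nontrivial linear combination over the good cells. An
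edge meets at most two cells, and therefore
$$
D[f] \le 2\sum\alpha_U^2 D[g_U] < \frac12\sum\alpha_U^2\|g_U\|^2 = \frac12\|f\|^2 .
$$
Hence $N_-(H) \ge S/(8M)$ by \eqref{gsr}, and $8M < C_1$.
\end{proof}

\begin{remark}\label{credit}
{\rm The use of a spectral embedding and of the path metric it induces on a planar graph is due to
J.R. Lee, S. Oveis Gharan and L. Trevisan \cite{LOT} (see \cite{LLPP} for magnetic Cheeger inequalities).
Cutting first into layers and then along root paths goes back to \cite{LT}. The extremal problem in Lemma
\ref{extremal} is modelled on the characterisation of extremal ellipsoids by their contact points \cite{John}.

The localisation in \cite{LOT} increases Rayleigh quotients by a constant factor, which here would mean a
change of the potential. The new ingredient is the choice of $W$. It is essential that \eqref{EL} holds
also at the points where $W$ vanishes. This makes every short path cheap to remove, and so allows one to make the
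quotients $D[g_U]/\|g_U\|^2$ as small as one likes by making the cells larger.}
\end{remark}

\section{A diamagnetic inequality}\label{Dia}

\begin{theorem}\label{diagraph}
Let $H$ be a planar Schr\"odinger matrix. Let $\tilde{H}$ be a Hermitian matrix with $r\times r$ blocks
$\tilde{H}_{xy}$ such that $\tilde{H}_{xx} = H_{xx}I$ and $\|\tilde{H}_{xy}\| \le |H_{xy}|$ for $x \ne y$. Then
$$
N_-(\tilde{H}) \le C_1 r\, N_-(H) .
$$
\end{theorem}
\begin{proof}
Adding a small positive constant to both matrices, we see that it is enough to prove the inequality
with $N_\le$ in place of $N_-$. Take $W$ from Theorem \ref{graph}. Since $\tilde{H}[u] \ge H[|u|]$, we have
$\tilde{H} + W > 0$. Let $\Lambda$ be the diagonal part of $H + W$, and write
$$
H + W = \Lambda^{1/2}(I - B)\Lambda^{1/2} , \ \ \ \tilde{H} + W = \Lambda^{1/2}(I - \tilde{B})\Lambda^{1/2} .
$$
The symmetric matrix $B$ has non-negative entries and $B < I$, so $\|B\| < 1$. Also,
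$\|\tilde{B}_{xy}\| \le B_{xy}$. Comparing the Neumann series term by term, we get
$\|(\tilde{H} + W)^{-1}_{xy}\| \le (H + W)^{-1}_{xy}$. By Lemma \ref{BS},
$$
N_\le(\tilde{H}) \le S(\tilde{H}, W) \le r\, S(H, W) \le C_1 r\, N_\le(H) . \qedhere
$$
\end{proof}

\begin{theorem}\label{dia}
For every open $\Omega \subseteq \mathbb{R}^2$, every real $V \in L_{1, \rm loc}(\Omega)$, and every
Hermitian $r\times r$ vector potential $A \in L_{2, \rm loc}(\Omega)$,
\begin{equation}\label{diaest}
N_-(\mathcal{E}_{A, V}) \le C_1 r\, N_-(\mathcal{E}_V) .
\end{equation}
\end{theorem}
\begin{proof}
Let $\mathcal{E}_{A, V}$ be negative definite on a finite-dimensional subspace
$\mathcal{L} \subset C_0^\infty(\Omega, \mathbb{C}^r)$. Choose an open set $\omega \Subset \Omega$ that contains
the supports of all functions in $\mathcal{L}$. Replace $A$ with a smooth compactly supported Hermitian
potential that is so close to it in $L_2(\omega)$ that the form remains negative definite on $\mathcal{L}$.

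Define $V_x$ and $\eta_h$ as in Lemma \ref{interp}, for the function equal to $V$ in $\omega$ and to zero
elsewhere. Let $X$ be the set of all $x \in h\mathbb{Z}^2$ such that $\phi_x$ is supported in $\omega$. On scalar
and on $\mathbb{C}^r$-valued functions supported in $X$ respectively, consider the forms
\begin{eqnarray*}
&& H[f] := (1 + \eta_h)\, a[f] - \sum_x V_x|f(x)|^2 , \\
&& \tilde{H}[f] := (1 + \eta_h)\sum_{x, k}\left|f(x + he_k) - e^{ihA_k(x)}f(x)\right|^2 - \sum_x V_x|f(x)|^2 .
\end{eqnarray*}
The matrices $e^{ihA_k(x)}$ are unitary, so $H$ and $\tilde{H}$ satisfy the conditions of Theorem
\ref{diagraph}. By Lemma \ref{interp}, $\mathcal{E}_V[Jf] \le H[f]$. Hence $N_-(H) \le N_-(\mathcal{E}_V)$.

If $h$ is small, the restriction of any $u \in \mathcal{L}$ to the lattice is supported in $X$. We have
$$
u(x + he_k) - e^{ihA_k(x)}u(x) = h(\partial_k u - iA_k u)(x) + O(h^2) ,
$$
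and $\sum_x \phi_x|u(x)|^2 \to |u|^2$ uniformly. Therefore $\tilde{H}[u|_X] \to \mathcal{E}_{A, V}[u]$ as $h \to 0$.
Since $\mathcal{L}$ is finite-dimensional, $u \mapsto \tilde{H}[u|_X]$ is negative definite on $\mathcal{L}$ for small
$h$. Thus
$$
\dim\mathcal{L} \le N_-(\tilde{H}) \le C_1 r\, N_-(H) \le C_1 r\, N_-(\mathcal{E}_V) . \qedhere
$$
\end{proof}

\begin{remark}
{\rm The proof works without change if $V$ is a signed Radon measure without atoms, since then one still
has $\eta_h \to 0$. Aharonov-Bohm fields are covered by removing the poles from $\Omega$.}
\end{remark}

Suppose $\mathcal{E}_V$ is bounded below in $L_2(\Omega)$. Let $\lambda_1(A) \le \lambda_2(A) \le \cdots$ be the
min-max values of $\mathcal{E}_{A, V}$, and let $\lambda_j$ be those of $\mathcal{E}_V$. If the spectra are
discrete, these are the eigenvalues of the corresponding Dirichlet operators.

\begin{corollary}\label{eigen}
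One has
\begin{equation}\label{eigenest}
\lambda_{C_1 rk + 1}(A) \ge \lambda_{k + 1} , \ \ \ k = 0, 1, 2, \dots ,
\end{equation}
and $\sum_j f(\lambda_j(A)) \le C_1 r\sum_j f(\lambda_j)$ for every non-increasing $f \ge 0$.
\end{corollary}
\begin{proof}
Let $\lambda = \lambda_{k + 1}$. Then $N_-(\mathcal{E}_{V + \lambda}) \le k$, and \eqref{diaest} gives
$N_-(\mathcal{E}_{A, V + \lambda}) \le C_1 rk$, which is \eqref{eigenest}. The second statement follows by
splitting the sum into blocks of length $C_1 r$.
\end{proof}

For $k = 0$, \eqref{eigenest} is the classical diamagnetic inequality.

\section{A sharp estimate for the number of negative eigenvalues}\label{Sharp}

Let $\Omega$ be a bounded open square, let $V \in L_\infty(\Omega)$ be real, and let $\mathbf{H}_V$ be the
operator $-\Delta - V$ on $L_2(\Omega)$ with the Dirichlet boundary condition. Set
\begin{equation}\label{defS}
\mathcal{S}(V, \Omega) := \inf_W \int_\Omega\int_\Omega W(x)\, G_W(x, y)^2\, W(y)\, dx\, dy ,
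\end{equation}
where the infimum is taken over all bounded $W \ge 0$ such that $\mathbf{H}_V + W$ is positive definite,
and $G_W$ is the Green function of $\mathbf{H}_V + W$.

\begin{theorem}\label{square}
There exists an absolute constant $C_2$ such that
$$
N_\le(\mathbf{H}_V) \le \mathcal{S}(V, \Omega) \le C_2\, N_\le(\mathbf{H}_V) .
$$
\end{theorem}
\begin{proof}
The first inequality follows from Lemma \ref{BS}. Let $k := N_\le(\mathbf{H}_V)$ and extend $V$ by zero.
We approximate $\mathbf{H}_V$ from below by a lattice operator, apply Theorem \ref{graph}, and transplant
the resulting $W$ to $\Omega$.

{\it Step 1: the lattice operator.} The Dirichlet eigenvalues of $-t\Delta - V$ on a concentric square
depend continuously on $t$ and on the size of the square. Indeed, after rescaling, the potential changes
continuously in $L_2$, and $W^1_2 \subset L_4$. So there exist $\delta \in (0, 1/4)$ and squares
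$\Omega \Subset \Omega' \Subset \Omega''$ such that $-(1 - 2\delta)\Delta - V$ has at most $k$ non-positive
Dirichlet eigenvalues on $\Omega''$. Below, $h$ is small enough, depending on $V$, $\delta$ and these squares.
In particular, $|V_x| \le h^2\|V\|_\infty \le 1$.

Let $Q_x$ be the square with the side $h$ and the centre $x \in h\mathbb{Z}^2$, and let $X$ be the set of
all $x$ such that $Q_x$ meets $\Omega'$. On functions supported in $X$, consider
$$
H[f] := (1 - \delta)\, a[f] - \sum_x V_x|f(x)|^2 .
$$
This is a planar Schr\"odinger matrix with $H_{xx} \le 5$. By Lemma \ref{interp},
$H[f] \ge \int\big((1 - 2\delta)|\nabla Jf|^2 - V|Jf|^2\big)$. Hence $N_\le(H) \le k$.

For $u \in \mathring{W}^1_2(\Omega')$ extended by zero, let $Pu(x)$ be the mean of $u$ over $Q_x$. Then
$$
Pu(x + he_j) - Pu(x) = \frac1{h^2}\int_{Q_x}\int_0^h \partial_j u(y + te_j)\, dt\, dy ,
$$
and the Cauchy-Schwarz inequality gives $a[Pu] \le \|\nabla u\|_2^2$. The Poincar\'e inequality on the
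squares $x + [-h, h]^2$ gives
$$
\Big|\sum_x \int V\phi_x\left(|u|^2 - |Pu(x)|^2\right)\Big| \le
\mbox{const}\, h\|V\|_\infty\|\nabla u\|_2\|u\|_2 \le \frac\delta2\, \|\nabla u\|_2^2 .
$$
Therefore
\begin{equation}\label{below}
\mathcal{E}_V[u] \ge H[Pu] + \frac\delta2\, \|\nabla u\|_2^2 , \ \ \ \forall u \in \mathring{W}^1_2(\Omega') .
\end{equation}

{\it Step 2: a bounded lattice potential.} Theorem \ref{graph} provides $W_0$ with $H + \frac12 W_0 \ge 0$
and $S(H, W_0) \le C_1 k$. If $w \ge 0$ and $H + w > 0$, then $(H + w)^{-1}_{xx} \ge 1/(5 + w(x))$, so
\begin{equation}\label{diag}
\sum_x \left(\frac{w(x)}{5 + w(x)}\right)^2 \le S(H, w) .
\end{equation}
Hence $E := \{x : \ W_0(x) > 1\}$ has at most $36C_1 k$ points. Let $E^+$ consist of $E$ and its neighbours
in $X$. It has $n \le 180C_1 k$ points. Define $W_1 := 10$ on $E^+$ and $W_1 := W_0$ elsewhere.

Given $f$, let $f'$ be equal to zero on $E$ and to $f$ elsewhere. Then
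$$
H[f'] \le H[f] + 4\sum_{E^+\setminus E}|f|^2 + \sum_E |f|^2 ,
$$
and so $(H + \frac12 W_1)[f] \ge (H + \frac12 W_0)[f'] \ge 0$. If $(H + W_1)[f] = 0$, then $W_1[f] = 0$. In this
case $f = 0$ on $E^+$ and $(H + W_0)[f] = 0$, i.e. $f = 0$. Thus $H + W_1 > 0$.

The quotients \eqref{quot} for $W_0$ and $W_1$ coincide on a subspace of codimension $n$, and the one for
$W_1$ does not exceed 2. The min-max principle and \eqref{diag} give
\begin{equation}\label{W1}
S_1 := S(H, W_1) \le 4n + S(H, W_0) \le 721C_1 k , \ \ \ \ \sum_x W_1(x)^2 \le 225\, S_1 .
\end{equation}

{\it Step 3: the potential in the plane.} Let $W := h^{-2}W_1(x)$ on $Q_x$, and let $\mathbf{L}$ be the
operator $-\Delta - V + W$ on $\Omega'$ with the Dirichlet condition. Jensen's inequality and \eqref{below} imply
\begin{equation}\label{below2}
\mathbf{L}[u] \ge (H + W_1)[Pu] + \frac\delta2\, \|\nabla u\|_2^2 .
\end{equation}
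So $\mathbf{L}$ is positive definite. Let $G$ be its Green function, and let $G_O$ be the Dirichlet Green
function of the same differential operator on an open set $O \subset \Omega'$. Both are extended by zero.
By the maximum principle, $0 \le G_O \le G$. In particular, $0 \le G_W = G_\Omega \le G$.

Let $\bar{G}_{xy}$ be the mean of $G$ over $Q_x\times Q_y$. For real $\xi$, \eqref{below2} gives
$$
\bar{G}[\xi] = \sup_u \big(2\langle\xi, Pu\rangle - \mathbf{L}[u]\big) \le
\sup_f \big(2\langle\xi, f\rangle - (H + W_1)[f]\big) = (H + W_1)^{-1}[\xi] ,
$$
where $u$ and $f$ are real. Thus $0 \le \bar{G} \le (H + W_1)^{-1}$ as matrices, and
\begin{equation}\label{avG}
\sum_{x, y} W_1(x)\, \bar{G}_{xy}^2\, W_1(y) \le S_1 .
\end{equation}

It remains to compare $G$ with $\bar{G}$. Suppose $Q_x$ meets $\Omega$, and let $O_x \subset \Omega'$ be the disk
with the centre $x$ and the radius $2h$. If $q \ge 0$ is in $L_2$, then $Gq - G_{O_x}q$ is a non-negative
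solution of $(-\Delta - V + W)u = 0$ in $O_x$, and it does not exceed $Gq$. Since $h^2|W - V| \le 11$,
Harnack's inequality (see \cite[Corollary 8.21]{GT}) and scaling give an absolute constant $C_3$ such that
\begin{equation}\label{harnack}
Gq \le G_{O_x}q + C_3\, h^{-2}\int_{Q_x} Gq \ \ \ \mbox{ on } \ Q_x .
\end{equation}
Let $q_x$ be equal to $h^{-2}$ on $Q_x$ and to zero elsewhere. Since $q$ is arbitrary and $G$ is symmetric,
\eqref{harnack} means that $G(\xi, \zeta) \le G_{O_x}(\xi, \zeta) + C_3(Gq_x)(\zeta)$ for almost all
$\xi \in Q_x$ and $\zeta$. If $Q_y$ also meets $\Omega$, we apply \eqref{harnack} on $Q_y$ with $q = q_x$ and get
$$
G(\xi, \zeta) \le G_{O_x}(\xi, \zeta) + C_3\, (G_{O_y}q_x)(\zeta) + C_3^2\, \bar{G}_{xy} , \ \ \
\xi \in Q_x , \ \zeta \in Q_y .
$$
The first two terms on the right vanish unless $|x - y| < 3h$. For small $h$, the Dirichlet eigenvalues of
$-\Delta - V + W$ on $O_x$ are at least half those of $-\Delta$. Hence the Hilbert-Schmidt norm of $G_{O_x}$
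is at most an absolute constant times $h^2$. Also, $\|q_x\|_2 = 1/h$. Therefore
$$
h^{-4}\int_{Q_x}\int_{Q_y} G^2 \le C_4\left(\bar{G}_{xy}^2 + \mathbf{1}_{\{|x - y| < 3h\}}\right)
$$
with an absolute constant $C_4$. Multiply this by $W_1(x)W_1(y)$ and sum. There are 25 lattice points $y$
with $|x - y| < 3h$, so \eqref{W1} and \eqref{avG} give
$$
\mathcal{S}(V, \Omega) \le C_4\Big(S_1 + 25\sum_x W_1(x)^2\Big) \le C_2\, k . \qedhere
$$
\end{proof}

Now let $V \in L_{1, \rm loc}(\mathbb{R}^2)$ be locally bounded below, e.g. $V \ge 0$. Set
$$
\Omega_n := (-n, n)^2 , \ \ \ V^{(n)} := \min\{V, n\} - \frac1n\, , \ \ \
\mathcal{S}(V) := \sup_{n \in \mathbb{N}} \mathcal{S}\left(V^{(n)}, \Omega_n\right) .
$$

\begin{theorem}\label{plane}
For every such $V$,
\begin{equation}\label{planeest}
N_-(\mathcal{E}_V) \le \mathcal{S}(V) \le C_2\, N_-(\mathcal{E}_V) .
\end{equation}
In particular, $\mathcal{S}(V)$ is infinite if and only if $N_-(\mathcal{E}_V)$ is infinite.
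\end{theorem}
\begin{proof}
Let $k_n$ be the number of non-positive Dirichlet eigenvalues of $-\Delta - V^{(n)}$ on $\Omega_n$. The form
$\mathcal{E}_{\min\{V, n\}}$ is negative definite on the span of the corresponding eigenfunctions, and hence
on a nearby $k_n$-dimensional subspace of $C_0^\infty(\Omega_n)$. So $k_n \le N_-(\mathcal{E}_V)$. Conversely,
if $\mathcal{E}_V$ is negative definite on a finite-dimensional subspace of $C_0^\infty(\mathbb{R}^2)$, then so
is $\mathcal{E}_{V^{(n)}}$ for large $n$, by dominated convergence. Thus $\sup_n k_n = N_-(\mathcal{E}_V)$, and it
remains to apply Theorem \ref{square}.
\end{proof}

\section{Comparison with other estimates}\label{Compar}

The choice $W = V \ge 0$ in \eqref{defS} gives the classical Birman-Schwinger bound, which is quadratic in
the coupling constant. On the other hand, the second inequality in \eqref{planeest} shows that every upper
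estimate for $N_-(\mathcal{E}_V)$ also bounds $\mathcal{S}(V)/C_2$. So the first inequality in \eqref{planeest} implies,
up to an absolute factor, all the estimates compared in \cite[Section 8]{Sha}. None of them implies it,
because each of their right-hand sides is infinite for some $V$ with $N_-(\mathcal{E}_V) < \infty$. For the
potentials of \cite[Theorem 9.5]{Sha}, $\mathcal{S}(\alpha V)$ reproduces the growth of
$N_-(\mathcal{E}_{\alpha V})$ as $\alpha \to 1 - 0$, whatever that growth is.

Theorem \ref{dia} transfers all these estimates to magnetic operators. For example, the Khuri-Martin-Wu
inequality \cite[Theorem 4.3]{Sha} becomes
$$
N_-(\mathcal{E}_{A, V}) \le C_5\, r\left(1 + \int_{\mathbb{R}^2} V(x)\ln(2 + |x|)\, dx +
\int_{|x| < 1} V_*(|x|)\ln\frac1{|x|}\, dx\right) ,
$$
where $V \ge 0$, \ $V_*$ is its non-increasing spherical rearrangement, and $C_5$ is absolute. The
two-dimensional magnetic estimates in \cite{BK, FLR, Kov, KR} are of a different nature. They use a
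nontrivial field to improve on the non-magnetic bounds, and their constants depend on the field.

Read in the opposite direction, \eqref{diaest} gives lower estimates for $N_-(\mathcal{E}_V)$. We use the
zero modes of Aharonov and Casher \cite{AC}. Let $\varphi$ be smooth and real,
$A = (-\partial_2\varphi, \partial_1\varphi)$, and $z = x_1 + ix_2$. Integration by parts gives
$$
\mathcal{E}_{A, V}[u] = \int_{\mathbb{R}^2}\left(4e^{-2\varphi}\left|\partial_{\bar{z}}(e^{\varphi}u)\right|^2
- (V - \Delta\varphi)|u|^2\right) dx , \ \ \ u \in C_0^\infty(\mathbb{R}^2) .
$$
Take $u = \eta\, e^{-\varphi}q(z)$, where $q$ is a polynomial and $\eta$ is a logarithmic cut-off function
with $\int|\nabla\eta|^2 \to 0$ and $\eta \to 1$. It follows that
\begin{equation}\label{AC}
V > \Delta\varphi \ \ \Longrightarrow \ \
N_-(\mathcal{E}_{A, V}) \ge \dim\left\{q : \ e^{-\varphi}q \mbox{ is bounded}\right\} .
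\end{equation}
Let $V \in C_0^\infty(\mathbb{R}^2)$ be real and let
$\varphi = \frac1{2\pi}\ln|\cdot| * V - \varepsilon\ln(1 + |x|^2)$. If $\varepsilon > 0$ is small, all polynomials
of degree less than $\frac1{2\pi}\int V$ are admissible in \eqref{AC}. Hence
$$
N_-(\mathcal{E}_V) \ge \frac{1}{2\pi C_1}\int_{\mathbb{R}^2} V(x)\, dx .
$$
This bound is due to A. Grigor'yan, Yu. Netrusov and S.-T. Yau \cite{GNY} for $V \ge 0$. See \cite{GNS} for
sign-changing potentials on closed surfaces.

\begin{remark}\label{four}
{\rm One cannot replace $C_1$ in \eqref{diaest} with a number less than 4. Let $V = 8(1 + |x|^2)^{-2}$. The
stereographic projection turns $\mathcal{E}_V$ into the form of $-\Delta - 2$ on the unit sphere, so
$N_-(\mathcal{E}_V) = 1$. For $\varphi = \frac32\ln(1 + |x|^2)$, one has $\Delta\varphi = \frac34 V$, and
\eqref{AC} gives $N_-(\mathcal{E}_{A, V}) \ge 4$.}
\end{remark}

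\section{Concluding remarks}

The forms $\mathcal{E}_V$ and $\mathcal{E}_{A, V}$ can be defined in the same way in any dimension, but
\eqref{diaest} is special to the plane.

\begin{theorem}\label{3d}
For any $d \ge 3$ and $n \ge 3$, there exist bounded compactly supported $V : \mathbb{R}^d \to \mathbb{R}$
and $A : \mathbb{R}^d \to \mathbb{R}^d$ such that
$$
N_-(\mathcal{E}_V) = 1 , \ \ \ N_-(\mathcal{E}_{A, V}) \ge n - 1 .
$$
\end{theorem}
\begin{proof}
See the Appendix.
\end{proof}

The definition of $\mathcal{S}(V)$ makes sense for $d = 3$ as well. The magnetic Green function is
dominated pointwise by $G_W$ (see \cite{AHS}), so $\mathcal{S}(V) \ge N_-(\mathcal{E}_{A, V})$. Hence the second
inequality in \eqref{planeest} also fails for $d = 3$, whatever the constant.

The quantity $\mathcal{S}(V)$ is not a norm of $V$, and no norm could satisfy \eqref{planeest}, since
$N_-(\mathcal{E}_{\alpha V})$ can become infinite at a finite value of $\alpha$. To use it, one has to choose
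$W$ and estimate a positive Green function, and Theorem \ref{plane} says that nothing is lost by proceeding
in this way. We have made no attempt to optimise the constants. The best constant in \eqref{diaest} lies
between $4$ and $2.1\cdot 10^7$, and we do not know its value.

\section{Appendix: \ Proof of Theorem \ref{3d}}

\begin{proof}
The complete graph on $n$ vertices can be drawn in $\mathbb{R}^d$ without crossings. Hence there exist
pairwise disjoint sets $U_1, \dots, U_n$, each a finite face-connected union of closed unit lattice cubes,
and pairwise disjoint closed unit lattice cubes $E_{jk}$, $j < k$, with the following property. The cube
$E_{jk}$ meets $U_j$ in one face, meets $U_k$ in the opposite face, and does not meet the other $U_l$. Let
$t \in [0, 1]$ be the coordinate in $E_{jk}$ that runs from the first of these faces to the second. Set
$A := \pi\nabla t$ in each $E_{jk}$ and $A := 0$ elsewhere. Let $\sigma := |U_j|^{-1}$ on $U_j$ and $\sigma := 0$
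elsewhere. Finally, let $b_\varepsilon$ be equal to $1/\varepsilon$ on the sets $U_j$, to $1$ on the cubes $E_{jk}$,
and to $\varepsilon$ elsewhere.

For $f \in C_0^\infty(\mathbb{R}^d)$, let $f_j$ be the mean of $f$ over $U_j$. The integral of $|\nabla f|^2$ over
$E_{jk}$ is at least the squared difference of the means of $f$ over the two faces. By the Poincar\'e and
trace inequalities in $U_j$ and $U_k$,
$$
\int_{E_{jk}}|\nabla f|^2 \ge \left(1 - \frac1n\right)|f_j - f_k|^2 - c\int_{U_j\cup U_k}|\nabla f|^2 , \ \ \
\int_{U_j}\sigma|f|^2 \le |f_j|^2 + c\int_{U_j}|\nabla f|^2 ,
$$
where $c$ does not depend on $f$ or $\varepsilon$. If $\sum_j f_j = 0$, then
$\sum_{j < k}|f_j - f_k|^2 = n\sum_j|f_j|^2$. So, for all small $\varepsilon$,
\begin{equation}\label{nonmag}
\int b_\varepsilon|\nabla f|^2 \ge (n - 1)\int\sigma|f|^2 \ \ \ \mbox{ whenever } \ \sum_j f_j = 0 .
\end{equation}

For $\xi \in \mathbb{C}^n$ with $\sum_j\xi_j = 0$, let
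$$
g_\xi := \xi_j \ \mbox{ on } U_j , \ \ \ \ g_\xi := e^{i\pi t}\big((1 - t)\xi_j - t\xi_k\big) \ \mbox{ on } E_{jk} .
$$
Extend $g_\xi$, linearly in $\xi$ and independently of $\varepsilon$, to a compactly supported Lipschitz
function on $\mathbb{R}^d$. Then $\int\sigma|g_\xi|^2 = |\xi|^2$ and
\begin{equation}\label{mag}
\int b_\varepsilon|(\nabla - iA)g_\xi|^2 = \sum_{j < k}|\xi_j + \xi_k|^2 + O(\varepsilon)|\xi|^2 =
\big(n - 2 + O(\varepsilon)\big)|\xi|^2 .
\end{equation}
Fix a small $\varepsilon$. Choose a smooth $w > 0$, constant outside a ball, such that $w^2 \ge b_\varepsilon$ and
$\|w^2 - b_\varepsilon\|_{L_1}$ is small. Then \eqref{nonmag} holds with $w^2$ in place of $b_\varepsilon$, and the
integral in \eqref{mag}, with the same replacement, is less than $(n - 1)|\xi|^2$ for $\xi \ne 0$. Set
$$
V := -\frac{\Delta w}{w} + (n - 1)\frac{\sigma}{w^2}\, .
$$
Integration by parts gives
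$$
\mathcal{E}_{A, V}[wf] = \int w^2|(\nabla - iA)f|^2 - (n - 1)\int\sigma|f|^2 ,
$$
and the same identity holds with $A = 0$. Hence $N_-(\mathcal{E}_V) \le 1$ and
$N_-(\mathcal{E}_{A, V}) \ge n - 1$. Since $\mathcal{E}_V[|u|] \le \mathcal{E}_{A, V}[u]$, we also have
$N_-(\mathcal{E}_V) \ge 1$.
\end{proof}

\end{document}
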